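# Shortest Paths and Depth-First Search Without Random Access

Claude

*Autonomous unpublished manuscript*

## Abstract

We compute exact single-source shortest paths (SSSP) in an arbitrary directed graph of size $N$, with integer lengths that may be negative, using $\tilde O(N/B)$ I/Os. This is within a polylogarithmic factor of the cost of reading the input. Even for breadth-first search (BFS) in sparse graphs, the previous bounds were about $n/\sqrt B$ in undirected graphs and $n$ in directed graphs. The algorithm is cache-oblivious, and in fact runs in near-linear time on a multitape Turing machine.

We also compute a depth-first search (DFS) tree of an undirected graph with $N^{1+o(1)}/B$ I/Os. This follows from a new parallel DFS algorithm with almost-linear work and subpolynomial depth.

## 1. Introduction

In the I/O model [AV88], an algorithm has a cache of $M$ words and pays for each transfer of a block of $B$ words. We assume only that $M\ge c_0B$ for an absolute constant $c_0$.

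The input is the edge list of a graph with $n\ge2$ vertices, $m$ edges, and integer lengths of absolute value at most $W$. A word holds a vertex name or a length. We put $N=n+m$ and assume $N\ge B$. The notation $\tilde O$ hides factors polynomial in $\log(NW)$.

### Previous results

Whether graph search can be done at nearly the cost of sorting has been a central question in this model since the 1990s [C+95]. The table gives the best bounds known to us for sparse graphs, with $B\le\sqrt n$ and $M\ll n$. Logarithmic factors are omitted.

| Problem | Previous I/Os | This paper |
|---|---|---|
| Undirected BFS | $n/\sqrt B$ [MM02] | $n/B$, deterministic |
| Undirected SSSP | $n/\sqrt B$ [MZ06] | $n/B$, deterministic |
| Directed BFS and SSSP | $n$ [C+95, BGVW00, IJT19] | $n/B$ |
| SSSP with negative lengths | $n$, by the RAM algorithm of [BNW22] | $n/B$ |
| Undirected DFS | $n$ [C+95, BGVW00] | $n^{1+o(1)}/B$ |

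Cao, Fineman, Russell and Yang [CFRY22] achieved $\tilde O(N/B)$ I/Os for strongly connected components and topological sorting, and hence for shortest paths in acyclic graphs. A recent parallel reduction from general graphs to acyclic graphs [HJS26] might combine with their work to give SSSP with $N^{o(1)}$ overhead. We have not seen this stated, and we use neither result.

For parallel DFS with near-linear work, the best depth was $\tilde O(\sqrt n)$, due to Ghaffari, Grunau and Qu [GGQ23]. Polylogarithmic depth required large polynomial work [AA88].

Demaine, Lincoln, Liu, Lynch and Vassilevska Williams [D+17] asked why sparse graph problems are so hard in the I/O model. They proposed the hardness assumptions that the known algorithms for SSSP, diameter and radius are optimal.

### New results

**Theorem 1.** There is a randomized multitape Turing machine that, given a directed graph and a source, either computes all distances from the source and a shortest-path tree, or reports that the graph has a negative cycle. It is always correct and takes $\tilde O(N)$ expected steps. For undirected graphs with nonnegative lengths, the same bound holds deterministically.

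Consequently, SSSP and BFS can be solved cache-obliviously with $\tilde O(N/B)$ I/Os, in expectation in the randomized case.

**Theorem 2.** A DFS tree of a connected undirected graph, with a given root, can be computed with high probability in $N^{1+o(1)}$ work and $N^{o(1)}$ depth on a PRAM. It can also be computed cache-obliviously with $N^{1+o(1)}/B$ I/Os.

Running Theorem 1 from every source gives all-pairs distances, diameter, radius, median and Wiener index in $\tilde O(nN/B)$ I/Os. For all-pairs distances in sparse graphs, this matches the cost of writing the output up to logarithmic factors. The previous bound for sparse weighted undirected graphs was $\tilde O(n^2/\sqrt B)$ [AMT04].

Thus the assumption of [D+17] is false for SSSP, and it is false for diameter and radius in weighted or directed graphs. Their conjectures on dense APSP, 3SUM, Orthogonal Vectors and Hitting Set are unaffected.

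### Method and credit

We would like to restrict each phase of a search to the vertices it is about to visit. A crude distance estimate suffices to predict these vertices. We obtain such estimates from a hierarchy of clusters, and we build each level of the hierarchy by searching with the levels below it.

The main new point is a hierarchy whose estimates work in *every induced subgraph* of an augmented directed graph, at a cost proportional to that subgraph's share of the data structure. As a result, neither the error nor the running time compounds across levels.

We use the following earlier ideas.

- The search recursion in Lemma 6, and the alternation between searching and building covers, follow Ghaffari and Trygub's distributed algorithms for undirected graphs [GT24].
- Our covers are a form of the path covers of Haeupler, Jiang and Saranurak [HJS25]; see also [Li25]. Estimating distances by jumping across ordered clusters is in the spirit of [AHW25].
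- Lemma 7 uses source halving from [CG21] and sampling from [BNW22].
- Section 5 adapts [BNW22, F+24, HJS25].
- The DFS algorithm uses the framework of Aggarwal and Anderson [AA88]. The new Lemma 8 replaces their exact minimum-weight matching by approximate disjoint paths.

The proof of Theorem 1 is self-contained. Theorem 2 uses two published flow results, stated in Section 6.

## 2. Computing on tapes

The following observation also appears in [D+17].

**Lemma 3.** $T$ steps of a multitape Turing machine can be simulated cache-obliviously with $O(1+T/B)$ I/Os.

*Proof.* Interleave the tapes in one array. During $B$ consecutive steps each head moves at most $B$ cells, so only $O(1)$ blocks are touched. ∎

From now on we count tape steps. Merge sort handles $p$ items in $\tilde O(p)$ steps, so lists can be grouped, joined and filtered within that bound.

We implement recursion with two stacks, one for pending data and one for returned values. Apart from its subcalls, a call pays only for the data that it receives, creates and returns. In particular, a small call is cheap regardless of the size of the input graph.

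A *program* is a list of instructions $x\leftarrow\min(x,y+c)$, where $x,y$ are variables and $c$ is a constant. All finite numbers below have $O(\log(NW))$ bits. The next lemma is a form of time-forward processing [C+95].

**Lemma 4.** Given the initial values of its variables, a program of $p$ instructions can be executed in $\tilde O(p)$ steps.

*Proof.* A single instruction is executed directly. Otherwise, use sorting to extract the values of the variables occurring in the first half. Execute that half recursively and merge the results back. Do the same for the second half. The cost satisfies $T(p)=2T(p/2)+\tilde O(p)$. ∎

## 3. Searching with a hierarchy

In Sections 3 and 4, $G=(V,E)$ is directed and has lengths in $\{1,\dots,W\}$. Paths may repeat vertices, and a single vertex is a path of length zero.

To *cut* a path into segments is to partition its vertex sequence into consecutive pieces. An edge between two pieces belongs to neither. We use the following fact for positive integers $K$.

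> **(∗)** A path of length less than $K\delta$ can be cut into at most $K$ segments, each of length less than $\delta$.

To see this, take maximal segments greedily. Every segment but the last, together with the following edge, has length at least $\delta$.

A sequence $(C_1,\dots,C_k)$ of vertex sets is a **$\delta$-cover** of a graph if every path of length less than $\delta$ can be cut into possibly empty segments $Q_1,\dots,Q_k$, in this order, with $Q_a\subseteq C_a$.

The sets may overlap, and every vertex belongs to at least one of them. Replacing a member $C$ by a $\delta$-cover of the subgraph induced by $C$ gives another $\delta$-cover.

### The hierarchy

Let $\mu_0(v)=1+\deg(v)$, counting both in-edges and out-edges. For a weight function $\mu$, write $\mu(U)=\sum_{v\in U}\mu(v)$. Fix

$$L=\lceil\log_2(nW)\rceil,\quad h=\lceil\log_{4/3}(3\mu_0(V))\rceil+1,\quad q=2hL,\quad \kappa=\lceil\log_2n\rceil+1.$$

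Let $\lambda$ be the least power of two greater than $2(\kappa+1)q$. All these parameters are $\tilde O(1)$.

A **hierarchy of height $i\le L$** consists of graphs $G_0=G,G_1,\dots,G_i$ on $V$ and sequences $\mathcal C_1,\dots,\mathcal C_i$ of vertex sets, called clusters. For $1\le j\le i$ we require:

- **(H1)** $\mathcal C_j$ is a $2^j$-cover of $G_{j-1}$.
- **(H2)** If $u,v$ lie in a common cluster of $\mathcal C_j$, then $\operatorname{dist}_G(u,v)\le\lambda2^j$.
- **(H3)** $G_j$ is $G_{j-1}$ together with an edge of length $\lambda2^j$ for every such ordered pair $(u,v)$.
- **(H4)** Let $k_j(v)\ge1$ count the clusters of $\mathcal C_j$ containing $v$, and put $\mu_j(v)=k_j(v)\mu_{j-1}(v)$. Then $\mu_j(V)\le e^{1/L}\mu_{j-1}(V)$.

Every $G_j$ has the same distances as $G$, although its induced subgraphs may have shorter distances than those of $G$. Also, $\mu_j(V)\le3\mu_0(V)=O(N)$.

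The added edges are stored implicitly, using *hubs*. A hub has a length, a set of tails and a set of heads, and it represents an edge from each tail to each head.

- Each edge of $G$ is a hub of level $0$.
- Each cluster of $\mathcal C_j$ is a hub of level $j$ and length $\lambda2^j$. All its vertices are both tails and heads. It is named by $j$ and its position in $\mathcal C_j$.

The *record* of $v$ lists the names and lengths of its hubs, and its role in each. The number of entries of level at most $j$ is at most

$$\deg(v)+k_1(v)+\dots+k_j(v)\le(j+1)\mu_j(v).$$

A vertex set $U$ is always passed together with its records, which have total size $\tilde O(\mu_i(U))$.

For the rest of this section, fix a hierarchy of height $i$.

### Predicting the search

**Lemma 5.** Given $F\subseteq A\subseteq V$ and $1\le\Delta\le\lambda2^i$, we can compute in $\tilde O(\mu_i(A))$ steps a set $\operatorname{Near}(A,F,\Delta)\subseteq A$ such that:

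- it contains every $v$ with $\operatorname{dist}_{G_i[A]}(F,v)<\Delta$;
- each of its vertices satisfies $\operatorname{dist}_{G_i[A]}(F,v)<2\lambda\Delta$.

*Proof.* We use a variable $d_v$ for each vertex and a variable $z_\eta$ for each hub that occurs in the records of $A$. There are two kinds of instruction.

- A *push* from a tail $u$ of $\eta$ is $z_\eta\leftarrow\min(z_\eta,d_u+\operatorname{len}(\eta))$.
- A *pull* into a head $v$ of $\eta$ is $d_v\leftarrow\min(d_v,z_\eta)$.

Let $\operatorname{Push}_j(X)$ consist of all pushes from $X$ to hubs of level at most $j$. Define $\operatorname{Pull}_j(X)$ similarly.

The program $\Pi_0(X)$ is empty. For $j\ge1$, the program $\Pi_j(X)$ has the following block for each cluster $C\in\mathcal C_j$ meeting $X$, in the order of $\mathcal C_j$:

1. $\operatorname{Pull}_{j-1}(X\cap C)$.
2. Push from all of $X\cap C$ to the hub $C$, then pull from that hub into all of $X\cap C$.
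3. $\Pi_{j-1}(X\cap C)$.
4. $\operatorname{Push}_{j-1}(X\cap C)$.

*Claim.* Let $Q$ be a path from $x$ to $y$ in $G_j[X]$ of length less than $2^j$. If $\Pi_j(X)$ is run from any state, the final value of $d_y$ is at most the initial value of $d_x$ plus $2\lambda\operatorname{len}(Q)$.

We use induction on $j$, noting that variables never increase. For $j=0$ the path is a single vertex.

For $j\ge1$, the path is too short to use an edge of level $j$, so it lies in $G_{j-1}$. By (H1), it can be cut into nonempty segments lying in successively later clusters. Consider a segment $Q'$ from $x'$ to $y'$ and the block of its cluster. Let $a$ be the value of $d_{x'}$ after line 1.

- If $\operatorname{len}(Q')<2^{j-1}$, line 3 gives $d_{y'}\le a+2\lambda\operatorname{len}(Q')$ by induction.
- Otherwise line 2 gives $d_{y'}\le a+\lambda2^j\le a+2\lambda\operatorname{len}(Q')$.

The edge to the next segment has level at most $j-1$. It is relaxed at its true length by line 4 of this block and line 1 of the next segment's block. Adding these inequalities proves the claim.

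Now set $d_v=0$ on $F$ and set all other variables to $\infty$. Run the sequence

$$\Pi_i(A),\quad \operatorname{Push}_i(A),\quad \operatorname{Pull}_i(A)$$

$\lambda$ times, and return $\{v\in A:d_v<2\lambda\Delta\}$.

Every finite $d_v$ is the length of a path from $F$ to $v$ in $G_i[A]$, which gives the second property. By (∗), a path of length less than $\Delta$ has at most $\lambda$ segments of length less than $2^i$. Each repetition handles one segment and the following edge. This gives the first property.

In the expansion of $\Pi_i(A)$, a vertex $v$ occurs in $k_i(v)\cdots k_j(v)$ blocks of level $j$. In each, it contributes $O(j\mu_{j-1}(v))$ instructions outside line 3. It therefore contributes $O(j\mu_i(v))$ instructions at level $j$, and the whole program has length $\tilde O(\mu_i(A))$.

We generate the program within the same bound. At level $j$, make $k_j(v)$ copies of the part of $v$'s record below level $j$, sort the copies by cluster, and recurse on each group. Lemma 4 then executes the program. ∎

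### Exact distances

**Lemma 6.** Given $S\subseteq U\subseteq V$, we can compute all distances from $S$ in $G_i[U]$ that are less than $\lambda2^i$, in $\tilde O(\mu_i(U))$ steps. The same holds for distances to $S$.

*Proof.* We define $\operatorname{Solve}(A,g,t,\Delta)$, where $\Delta$ is a power of two and $g:A\to\{t,t+1,\dots\}\cup\{\infty\}$. Put

$$g^*(v)=\min_{u\in A}\bigl(g(u)+\operatorname{dist}_{G_i[A]}(u,v)\bigr).$$

The call must return the vertices with $g^*(v)<t+\Delta$, together with these values.

1. Let $F=\{v:g(v)<t+\Delta\}$. If $F=\emptyset$ or $\Delta=1$, return $F$ with the values $g$.
2. Let $A'=\operatorname{Near}(A,F,\Delta)$.
3. Let $X=\operatorname{Solve}(A',g,t,\Delta/2)$.
4. Obtain $g'$ on $A'\setminus X$ from $g$ by relaxing all edges of $G_i$ that leave $X$, using the returned values. This takes one round of pushes and pulls.
5. Return $X$ together with $\operatorname{Solve}(A'\setminus X,g',t+\Delta/2,\Delta/2)$.

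The initial call is $\operatorname{Solve}(U,g,0,\lambda2^i)$, with $g=0$ on $S$ and $g=\infty$ elsewhere.

*Correctness.* Line 1 is correct because lengths are positive integers.

A path attaining a value $g^*(v)<t+\Delta$ starts in $F$ and has length less than $\Delta$, so it lies in $A'$. Restricting to $A'$ therefore loses no required vertex and preserves $\min(g^*,t+\Delta)$.

Take $g^*$ with respect to $A'$. On $A'\setminus X$ we have $g'\ge g^*\ge t+\Delta/2$, so the call in line 5 is legal. The triangle inequality gives $(g')^*\ge g^*$. Cutting an optimal path after its last vertex in $X$, if it has one, gives the reverse inequality. So line 5 returns the remaining vertices with the right values.

*Cost.* Let $D(v)=\operatorname{dist}_{G_i[U]}(S,v)$. The preceding argument shows inductively that every call satisfies

$$\min(g^*(v),t+\Delta)=\min(D(v),t+\Delta)\qquad\text{for all }v\in A.$$

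Hence $D\ge t$ on $A$, and $D<t+\Delta$ on $F$. By Lemma 5, every $v\in A'$ satisfies

$$t\le D(v)<t+(2\lambda+1)\Delta.$$

At a fixed recursion depth, the values of $t$ are distinct multiples of $\Delta$. Thus each vertex belongs to $A'$ in at most $2\lambda+1$ calls at that depth.

Apart from its subcalls, a call costs $\tilde O(1+\mu_i(A))$. Except at the root, charge this to its parent's set $A'$, which is nonempty and contains $A$. There are $\tilde O(1)$ depths, so the total is $\tilde O(\mu_i(U))$.

Finally, reversing all edges and the order of every $\mathcal C_j$ gives a hierarchy for the reversed graph. This handles distances to $S$. ∎

## 4. Building the hierarchy

Suppose we have a hierarchy of height $i<L$. Write $H=G_i$, $\mu=\mu_i$ and $\delta=2^{i+1}$.

**Lemma 7.** Given a nonempty $U\subseteq V$, in expected $\tilde O(\mu(U))$ steps we can find a $\delta$-cover of $H[U]$ with at most three members and total weight at most $(1+2/q)\mu(U)$. Each member either has weight at most $\frac34\mu(U)$, or is marked *finished* and has all pairwise distances in $G$ at most $\lambda\delta$. If $G$ is undirected, no randomness is needed.

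*Proof.* Put $\nu=\mu/\mu(U)$. Let $\operatorname{Out}(S,r)$ be the set of vertices at distance at most $r$ from $S$ in $H[U]$, and define $\operatorname{In}(S,r)$ symmetrically. Put $\rho=\kappa q\delta$.

All radii below are at most $\rho+q\delta<\lambda2^i$. One application of Lemma 6 therefore gives all the balls we need around one set in one direction.

For any $S$ and $a$, both of the following are $\delta$-covers of $H[U]$:

$$\bigl(U\setminus\operatorname{Out}(S,a),\ \operatorname{Out}(S,a+\delta)\bigr),\qquad \bigl(\operatorname{In}(S,a+\delta),\ U\setminus\operatorname{In}(S,a)\bigr).\tag{1}$$

For the first, cut a path just before its first vertex in $\operatorname{Out}(S,a)$. The second is symmetric.

Call $a$ *thin*, for the given direction, if the two members overlap in $\nu$-weight at most $1/q$. Among $r,r+\delta,\dots,r+(q-1)\delta$ some radius is thin, because the overlaps are disjoint.

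We have two ways to produce the cover.

**A central vertex.** Call $s$ *central* if both $\operatorname{Out}(s,\rho)$ and $\operatorname{In}(s,\rho)$ have $\nu$-weight at least $1/4$. Given such a vertex, choose a thin out-radius $a$ and a thin in-radius $b$ in $[\rho,\rho+(q-1)\delta]$. With $O=\operatorname{Out}(s,a+\delta)$, output

$$\bigl(U\setminus\operatorname{Out}(s,a),\quad O\cap\operatorname{In}(s,b+\delta),\quad O\setminus\operatorname{In}(s,b)\bigr).$$

Applying the two covers in (1) in turn shows that this is a $\delta$-cover. Its total $\nu$-weight is at most $1+2/q$. The first and third members have weight at most $3/4$. Any two vertices of the middle member are joined through $s$ by a path of length at most $2(\rho+q\delta)<\lambda\delta$. We mark that member finished.

**A probe.** Given $S$ with $\nu(S)\ge1/4$, set $r=0$ and repeat the following steps. They maintain $\nu(\operatorname{Out}(S,r))\ge1/4$.

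1. If $\nu(\operatorname{Out}(S,r+q\delta))\le3/4$, choose a thin $a\in[r,r+(q-1)\delta]$ and output the first cover in (1). Both members have weight at most $3/4$.
2. Otherwise increase $r$ by $q\delta$. If $S$ is a single vertex, return that vertex.
3. Split $S$ into two halves by cardinality. Keep a half whose out-ball of radius $r$ has weight at least $3/8$. One exists because the union of the two balls has weight greater than $3/4$.

There are at most $\kappa$ iterations. So the probe either outputs a valid cover or returns a vertex $s$ of the original set $S$ with $\nu(\operatorname{Out}(s,\rho))>3/4$. A probe can also be run with in-balls.

If $G$ is undirected, then $H$ is symmetric. Probing $S=U$ gives a cover or a central vertex, and we are done.

In the directed case, sample $\lceil8\ln(8n)\rceil$ vertices independently from $\nu$, and search from each in both directions. For every $v$, estimate $\nu(\operatorname{Out}(v,\rho))$ and $\nu(\operatorname{In}(v,\rho))$ by the fraction of samples in each ball. By Hoeffding's inequality and a union bound, all estimates are within $1/4$ with probability at least $1/2$. Suppose they are.

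If both estimates of some vertex are at least $1/2$, that vertex is central. Otherwise, in one of the two directions, the vertices with estimate below $1/2$ form a set $S$ of weight at least $1/2$. Each has a ball of weight below $3/4$ in that direction. A probe of $S$ therefore cannot return a vertex, and must output a cover.

We check centrality exactly. If that check fails, or the probe returns a vertex, we sample again. The expected number of attempts is at most two, and each uses $\tilde O(1)$ searches. ∎

To build $\mathcal C_{i+1}$, start with the sequence $(V)$. In each round, replace every unfinished member by its cover from Lemma 7, discarding empty sets.

Unfinished weights shrink by a factor of $3/4$ per round, and nonempty sets have weight at least one. After $h$ rounds all members are therefore finished. At all times the total weight is at most

$$(1+2/q)^h\mu_i(V)\le e^{1/L}\mu_i(V).$$

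The final sequence satisfies (H1) and (H2). It satisfies (H4) because

$$\mu_{i+1}(V)=\sum_{C\in\mathcal C_{i+1}}\mu_i(C).$$

Each round takes $\tilde O(N)$ expected steps. One more sort adds the new hubs to the records, giving (H3).

**Proof of Theorem 1 for nonnegative lengths.** First suppose the lengths are positive. The hierarchy of height zero is just $G$. Extend it $L$ times, then apply Lemma 6 with $U=V$. All finite distances are below $2^L$, and $G_L$ has the same distances as $G$, so this computes them all. Choosing a tight incoming edge of $G$ at each reachable vertex other than the source gives a shortest-path tree.

To allow zero lengths, replace $w$ by $nw+1$. A simple path has fewer than $n$ edges. Hence the resulting tree is also a shortest-path tree for $w$, and the distances are recovered by dividing by $n$ and rounding down.

For a BFS ordering, sort the edges by level and process the levels in turn, ranking each vertex by its earliest parent. This takes $\tilde O(N)$ further steps. Lemma 3 gives the I/O bounds. ∎

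## 5. Negative lengths

For lengths $c$ and a potential $p$, write $c_p(u,v)=c(u,v)+p(u)-p(v)$. Call $p$ *feasible* if $c_p\ge0$. Write $|Q|$ for the number of edges of a path $Q$.

**Scaling.** Start with $c=(n+1)w$ and the least power of two $b\ge1$ such that $c\ge-2b$. A round finds a feasible integer potential $p$ for $c'=c+b$, replaces $c$ by $c_p\ge-b$, and halves $b$.

After the round with $b=1$, we have $c\ge-1$. Every simple cycle $Z$ then satisfies $(n+1)w(Z)=c(Z)\ge-n$, so $w(Z)\ge0$.

Under the nonnegative lengths $c+1$, a simple path $Q$ has length $(n+1)w(Q)+|Q|$ plus a known term depending only on its endpoints. One nonnegative computation thus gives the distances and a shortest-path tree for $w$.

It remains to implement a round in $\tilde O(N)$ expected steps. Assume for now that $G$ has no negative cycle. Then $c'\ge-b$, and $c'(Z)\ge b|Z|$ for every closed walk $Z$.

**Paths inside a cluster.** Put $\ell=\max(c',1)$, so that $c'\le\ell\le c'+2b$. Build a full hierarchy for the lengths $\ell$, with $L$ and $\lambda$ chosen for those lengths. Let $\mathcal C_0$ be the sequence of singletons, which is a $1$-cover, and let $\mathcal C_{L+1}=(V)$.

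For $v\in U$, let $p_U(v)$ be the least $c'$-length of a path in $G[U]$ ending at $v$. This potential is feasible on $G[U]$ and takes values in $[-(n-1)b,0]$. Each value is attained by a simple path $Q$ with $c'(Q)\le0$.

Suppose $U$ lies in a member of $\mathcal C_j$, where $j\ge1$. We claim that $Q$ can be cut into at most $K=4\lambda+1$ segments of $\ell$-length less than $2^{j-1}$.

For $j=L+1$, one segment suffices. Otherwise, by (H2), close $Q$ into a walk $Z$ by adding a path of $\ell$-length at most $\lambda2^j$. Then

$$b|Q|\le c'(Z)\le\lambda2^j,\qquad \ell(Q)\le c'(Q)+2b|Q|\le4\lambda\,2^{j-1}.$$

The claim follows from (∗).

**Computing $p_U$.** We recurse on $j$, starting from $U=V$ and $j=L+1$. For $j=0$, return zero.

For $j\ge1$, intersect $U$ with the members of $\mathcal C_{j-1}$. Recursively compute the potential of each nonempty intersection. Write down the list of these intersections $K$ times, and call the resulting list $U_1,U_2,\dots$

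Build a graph $\Gamma$ with a vertex $(v,a)$ for every $v\in U_a$. Let $\operatorname{next}(v,a)$ be the first copy $(v,a')$ with $a'>a$, if there is one. Include the following edges whenever their endpoints exist:

- for each edge $(u,v)$ of $G[U]$, edges of length $c'(u,v)$ from $(u,a)$ to $(v,a)$ and to $\operatorname{next}(v,a)$;
- an edge of length zero from $(v,a)$ to $\operatorname{next}(v,a)$;
- an edge of length zero from a new source to every vertex.

Every path from the source projects to a path in $G[U]$ of the same length. Conversely, by the claim and (H1), each optimal path $Q$ can be cut into segments lying in successively later sets $U_a$. It therefore lifts to $\Gamma$. So $p_U(v)$ is the least distance from the source to a copy of $v$.

Give the source potential zero, and give $(v,a)$ the potential $p_{U_a}(v)-anb$. This is feasible on the source edges and within each layer. An edge to a later layer has reduced length at least

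$$-b-(n-1)b+nb=0.$$

The algorithm for nonnegative lengths therefore computes the distances in $\Gamma$.

**Cost.** The graph $\Gamma$ is built by sorting and has size $O(\sum_a\mu_0(U_a))$. Over all calls with a fixed $j$, a vertex $v$ has $K\,k_L(v)\cdots k_{j-1}(v)$ copies, where $k_0=1$. The total size for that $j$ is $O(K\mu_L(V))=\tilde O(N)$. All numbers are polynomial in $NW$, so the round takes $\tilde O(N)$ expected steps.

**Negative cycles.** On an arbitrary input, check that each computed $p_U$ is feasible on $G[U]$ and lies in $[-(n-1)b,0]$. A failed check proves that $G$ has a negative cycle. As long as the checks pass, all nonnegative computations are legal and the time bound holds. If every check passes, the final lengths $c\ge-1$ certify that there is no negative cycle. This completes the proof of Theorem 1. ∎

## 6. Depth-first search

In this section $G$ is connected and undirected, and paths are simple. Call a parallel computation *fast* if it has $N^{1+o(1)}$ work and $N^{o(1)}$ depth. Connected components, spanning trees, paths and depths in trees, and list ranking have standard fast algorithms. We also use two flow results.

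- **Approximate flow** [H+25, Theorems 1.1 and 1.2]. Take an undirected graph with polynomially bounded integer edge and vertex capacities, and let $\varepsilon\ge1/\operatorname{polylog}n$. A fractional $(1+\varepsilon)$-approximate maximum $s$–$t$ flow, given by its edge values, has a fast randomized algorithm.
- **Rounding** [Coh95]. In a directed network with integer capacities, a fractional flow can be rounded to an integral one, losing at most one unit of value, in near-linear work and polylogarithmic depth.

Put $\beta=\lfloor\log_2n\rfloor+1$ and $\gamma=1/(1600\beta)$. The two results give a fast algorithm that finds at least $(1-\gamma)f$ vertex-disjoint paths between two vertex sets, where $f$ is the maximum possible number.

To see this, take $c=\lceil2/\gamma\rceil$ copies of the graph with unit capacities and a common source and sink. Use $\varepsilon=\gamma/2$, split vertices, and round. If $f\ge1$, the resulting value is at least

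$$(1-\gamma/2)cf-1\ge(1-\gamma)cf.$$

Extract the paths in the best copy by list ranking. We pad auxiliary graphs to at least $n$ vertices so that this accuracy is permitted.

### Separators and linkages

A vertex set is *separating* if deleting it leaves only components with at most $n/2$ vertices. A *separator* is a family of disjoint paths whose union is separating.

We maintain a separator whose paths are labeled *long*, *short* or *junk*. These are only labels. There are $t\ge1$ long paths, and the vertices of each are numbered $1,2,\dots$ from a designated end, its *tip*.

A *link* is a path from a vertex of a long path to a vertex of a short path whose inner vertices avoid the separator. A *linkage* is a set of disjoint links that uses each long path and each short path at most once.

Suppose links may start only in prescribed prefixes of the long paths. Form an auxiliary graph by contracting each nonempty prefix to a source node, contracting each short path to a sink node, and deleting the rest of the separator. A linkage gives disjoint source–sink paths in this graph. Conversely, disjoint source–sink paths can be trimmed to a linkage of the same size.

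We can thus find a *near-maximum* linkage, meaning one within a factor $1-\gamma$ of the maximum, by a fast computation. We can also forbid any chosen inner vertices and short paths.

The *stubs* of a linkage $P$ are the prefixes of its long paths that end just before its links start. A *second linkage* is a linkage that starts in the stubs and shares no inner vertex and no short path with $P$.

Set $r=\lceil(\ln n)/\gamma\rceil+1$ and $\theta=\gamma t/(4r\beta^2)$.

**Lemma 8.** A fast computation finds one of the following:

- **(a)** a linkage $P$ with $|P|\ge\theta$, for which every second linkage has at most $5\gamma|P|$ links;
- **(b)** at least $t/2$ long paths, such that every linkage starting in them has at most $\gamma t$ links.

*Proof.* We run a binary search on all long paths at once. Each starts with $\mathrm{lo}=0$ and $\mathrm{hi}=2^\beta$, and there are $\beta$ stages.

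In a stage, each long path allows the starting positions up to its own $\mathrm{mid}=(\mathrm{lo}+\mathrm{hi})/2$. Repeatedly compute a near-maximum linkage from the long paths not yet linked in this stage. Different linkages may share inner vertices and short paths. Keep each linkage with at least $\theta$ links. At the first smaller one, discard it and end the stage.

Long paths used by a kept linkage then set $\mathrm{hi}=\mathrm{mid}$. The others set $\mathrm{lo}=\mathrm{mid}$.

*Early exit.* Suppose two consecutive kept linkages $P,P^+$ in one stage satisfy $|P^+|\ge(1-\gamma)|P|$. We stop at once and claim that $P$ satisfies (a).

Let $f$ be the optimum in the auxiliary graph used for $P$. By Menger's theorem, some $f$ nodes meet all source–sink paths in it. Say $x$ of them are sources and $z$ are not.

Let $P'$ be any second linkage. The links of $P$, $P^+$ and $P'$ all give paths in this auxiliary graph. The linkages $P$ and $P^+$ share no source, while $P$ and $P'$ share only sources. Counting paths through the cut gives

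$$|P|+|P^+|\le x+2z,\qquad |P|+|P'|\le2x+z.$$

Add these inequalities and use $|P|\ge(1-\gamma)f$ and $|P^+|\ge(1-2\gamma)f$. The result is

$$|P'|\le4\gamma f\le5\gamma|P|.$$

*No early exit.* Until an early exit, the kept linkages in a stage shrink by a factor of $1-\gamma$ each time. So a completed stage keeps at most $r$ of them, and the whole computation is fast.

When a stage ends, every linkage from the allowed prefixes of its unlinked paths has size at most $\theta/(1-\gamma)\le2\theta$. Group the long paths by the stage in which their final value of $\mathrm{lo}$ was set. It follows that every linkage starting in the final prefixes $[1,\mathrm{lo}]$ has size at most

$$2\theta\beta=\frac{\gamma t}{2r\beta}.\tag{2}$$

A path that was never linked ends with $\mathrm{lo}=2^\beta-1\ge n$. If there are at least $t/2$ such paths, (2) gives (b).

Otherwise, take from every path that was ever linked its link from the last such stage. This link starts at a position at most the final value $\mathrm{hi}=\mathrm{lo}+1$. These links come from at most $r\beta$ linkages, so at least $t/(2r\beta)\ge\theta$ of them belong to a single linkage. Let $P$ consist of those links. Its stubs lie in the prefixes $[1,\mathrm{lo}]$, so (2) bounds every second linkage by $\gamma|P|$. ∎

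**Lemma 9.** Given a separator with $k\ge10$ paths, a fast computation finds one with at most $\frac{79}{80}k$ paths.

*Proof.* Label $t=\lfloor k/10\rfloor$ paths long and the rest short, so $10t\le k\le20t$. We proceed in phases. We show below that there are never more than $t/8$ junk paths.

In each phase, apply Lemma 8. In case (b), put $P=\emptyset$ and treat the selected long paths, in their entirety, as the stubs.

Compute an inclusion-maximal second linkage $P'$ by repeatedly adding a near-maximum linkage of what remains. Each repetition at least halves the remaining optimum, so $O(\log n)$ repetitions suffice.

Define three sets:

- $X$ is the union of the stubs not used by $P'$;
- $Y$ is the union of the short paths used by neither $P$ nor $P'$;
- $Z$ consists of all vertices of the separator, of $P$ and of $P'$.

By maximality, no component of $G-Z$ has neighbors in both $X$ and $Y$.

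At least one of $Z\setminus X$ and $Z\setminus Y$ is separating. Otherwise each leaves a component with more than $n/2$ vertices. These two components share a vertex $v$, and $v\notin Z$ because $X$ and $Y$ are disjoint. The component of $v$ in $G-Z$ has at most $n/2$ vertices, so it is a proper subset of both. It must then have neighbors in both $X$ and $Y$, a contradiction.

We test the two sets by computing connected components.

*If $Z\setminus Y$ is separating,* we stop. It consists of $t$ long paths, at most $2t$ short paths, at most $2t$ link interiors, and the junk. This is at most $6t\le0.6k$ paths.

*If $Z\setminus X$ is separating in case (b),* delete the long paths in $X$, add the link interiors of $P'$, and stop. The number of paths is at most

$$k+t/8-t/2+2\gamma t\le k-t/4\le\tfrac{79}{80}k.$$

*If $Z\setminus X$ is separating in case (a),* rebuild each long path used by $P$. The new path runs from its non-tip end to the start of its link, along the link, and then along the short path to its farther end. That end is the new tip. The remainder of the short path, if nonempty, stays short and has less than half its former vertices.

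The stubs used by $P'$ and the nonempty link interiors of $P'$ become junk. The new family consists of disjoint paths with union $Z\setminus X$, so it is a separator. We begin the next phase.

Each short path can be halved at most $\beta$ times. Hence $\sum|P|\le k\beta\le20t\beta$ over the phases that continue. There are at most $20t\beta/\theta=\operatorname{polylog}n$ such phases. The number of junk paths they create is at most

$$\sum2|P'|\le10\gamma\sum|P|\le200\gamma\beta t=t/8.\qquad∎$$

**Proof of Theorem 2.** Start with the separator consisting of all single vertices. After $O(\log n)$ applications of Lemma 9, it has at most nine paths. The remaining construction is that of [AA88].

We grow a tree $T$ from the root, maintaining two invariants:

- every edge of $G$ with both ends in $T$ joins an ancestor to a descendant;
- the neighbors in $T$ of each component of $G-T$ lie on one path from the root.

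Deleting the root leaves at most ten separator pieces. While a piece remains, take a component of $G-T$ containing one, and let $x$ be that component's deepest neighbor in $T$. Follow a path from $x$ through the component until it first meets any remaining piece. Continue along that piece to its farther end, and attach the whole path below $x$.

This preserves both invariants, halves one piece, and leaves the other pieces intact. After at most $10\beta$ steps, $T$ contains the separator, so each component of $G-T$ has at most $n/2$ vertices.

Recurse on these components in parallel. Root each at a vertex adjacent to its deepest neighbor in $T$, and attach the resulting tree there. Every edge of $G$ then joins an ancestor to a descendant, so the result is a DFS tree.

The recursion has depth $O(\log n)$, and the subgraphs at each depth are disjoint. The algorithm is therefore fast. To obtain high probability also on small subgraphs, repeat each flow computation $O(\log N)$ times, for the original $N$, and keep the largest valid answer.

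Finally, a PRAM step can be simulated on tapes by sorting its memory requests together with the list of occupied memory cells [C+95]. These lists have size $N^{1+o(1)}$, and there are $N^{o(1)}$ steps. Lemma 3 gives $N^{1+o(1)}/B$ I/Os. ∎

## 7. Limitations

The polylogarithmic factor in Theorem 1 is large and has not been optimized. The theorem improves on earlier I/O bounds once $B$ exceeds a fixed power of $\log(NW)$. The I/O bound in Theorem 2 is an improvement on sparse graphs whenever $B\ge n^\varepsilon$ for a fixed $\varepsilon>0$.

We leave open directed DFS, a deterministic algorithm for directed shortest paths, and bounds independent of $W$.
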